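# Gromov–Witten Theory of Complete Intersections in Homogeneous Spaces via Broken Trajectories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gromov–Witten classes of every smooth complete intersection in a rational homogeneous space $G/P$ are tautological in cohomology, in all genera and with arbitrary insertions. There is no restriction on the group, the parabolic subgroup, or the degrees. The proof applies to a larger class of ambient spaces, including smooth Schubert varieties and Bott–Samelson varieties. We degenerate the ambient space to a space of broken trajectories of a $\mathbb G_m$-action. Localization then reduces the problem to toric hypersurfaces whose Newton polytopes are lecture hall simplices.

## 0. Introduction

### 0.1. Overview

Let $X$ be a smooth complex projective variety. For $2g-2+n>0$, a curve class $\beta$, classes $\alpha_i\in H^*(X,\mathbb Q)$ and integers $k_i\ge0$, consider the *Gromov–Witten class*
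$$\pi_*\Big(\prod_{i=1}^n\psi_i^{k_i}\,\mathrm{ev}_i^*(\alpha_i)\cap[\overline{\mathcal M}_{g,n,\beta}(X)]^{\rm vir}\Big)\in H^*(\overline{\mathcal M}_{g,n},\mathbb Q).$$
We call $X$ *tautological* if all these classes lie in the tautological ring. A conjecture going back to Levine and Pandharipande [LP] predicts that every $X$ is tautological.

Argüz, Bousseau, Pandharipande and Zvonkine reduce the Gromov–Witten theory of complete intersections in projective space to that of projective spaces. They deduce that these complete intersections are tautological [ABPZ, Theorems D and E], and ask about toric and homogeneous ambient spaces. Maulik and Ranganathan [MR] treat products of projective spaces, and more generally toric complete intersections whose Newton polytopes have regular unimodular triangulations.

We settle the tautological question for all rational homogeneous spaces. Throughout, a *complete intersection of type $(L_1,\dots,L_s)$* is the zero locus of a transverse section of a sum of line bundles $L_1\oplus\dots\oplus L_s$.

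**Theorem A.** *Let $G$ be a connected semisimple group and $P$ a parabolic subgroup. Every complete intersection in $G/P$ is tautological.*

Primitive and odd insertions are allowed. The proof does not use the classification of root systems, so it covers orthogonal flag varieties and the exceptional types on the same footing as Grassmannians.

### 0.2. Linear sections

The induction of [ABPZ] factors an equation into two equations of smaller degree, and ends with linear sections of the ambient space. In projective space these are again projective spaces. In $G/P$ they can have large primitive cohomology and no torus action, and their equations cannot be factored further.

We continue the reduction with other degenerations. We call a variety *elementary* if it is obtained from the point by deformations, semistable smoothings, blow-ups, and passage from the fixed locus of a torus action to the whole variety (Definition 1.1). Known reconstruction theorems imply that elementary varieties are tautological.

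### 0.3. Broken trajectories

Let $Y$ carry an action of a torus $T$ with finitely many orbits of dimension at most one. Suppose that the attracting and repelling cells of a generic $\mathbb G_m\subset T$ meet transversally. Such a $Y$ is the simplest example of a *transverse chain*. A general transverse chain (Definition 3.1) consists of several such varieties $Y_j$, and its total space is a fiber product of them.

**Theorem B.** *Let $Y$ be the total space of a transverse chain with factors $Y_j$. Let $L_1,\dots,L_s$ be tensor products of pull-backs of globally generated line bundles on the factors. Every complete intersection of type $(L_1,\dots,L_s)$ in $Y$ is elementary, and hence tautological.*

The proof has three steps.

- We degenerate $Y$ to a space of broken trajectories, and rescale the weight components of each equation by a *concave* function of the weight. Only the weights of the breaking points survive in the limit.
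- After a deformation, each stratum of the special fiber has a torus action preserving the equations. Its fixed components are complete intersections in toric varieties.
- The resulting Newton polytopes are lecture hall simplices. We cut them into unimodular simplices by successive regular subdivisions.

### 0.4. Further ambient spaces

**Theorem C.** *The following varieties are elementary, and hence tautological:*

1. *complete intersections of globally generated line bundles in a smooth Schubert variety of any $G/P$, or in a tower of projectivizations of split vector bundles over it;*
2. *complete intersections of globally generated line bundles in a Bott–Samelson variety;*
3. *transverse zero loci, in a Grassmannian, of any direct sum of bundles $\mathcal O(d)$, $\mathcal U^\vee(d)$ and $\mathcal Q(d)$ with varying $d\ge0$, where $\mathcal U$ and $\mathcal Q$ are the universal subbundle and quotient bundle.*

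Part (1) includes cyclic covers of $G/P$ branched along a smooth divisor, since these are hypersurfaces in bundles $\mathbb P(\mathcal O\oplus L)$.

### 0.5. What remains open

We do not prove the analogue of Theorem A for arbitrary smooth toric varieties. Their cells need not be transverse, and a toric degeneration can end with an empty simplex of volume greater than one, which cannot be subdivided.

We also do not claim an effective algorithm as in [ABPZ, Theorem D], because the degeneration theorem of [MR] that we use is only partly constructive.

### 0.6. Related work

The Gromov–Witten input is not ours. It comes from [ABPZ, Fan, GP, MM, MR] and is collected in §1.2.

Broken trajectories are standard in Morse theory. The space describing a single break is Drinfeld's interpolation [Dr], and related spaces appear in [MM]. Our degeneration is close in spirit to Chirivì's degeneration of $G/P$ to a union of toric varieties [Ch] and to Knutson's work on Białynicki-Birula decompositions [Kn].

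Lecture hall simplices are studied in [SS]. They are conjectured in [HOT] to have unimodular triangulations. We need only successive subdivisions, which need not match along common faces.

## 1. Elementary varieties

All varieties are complex and may be empty or disconnected. A *semistable degeneration* is a projective morphism from a smooth variety to a smooth connected pointed curve whose special fiber is a reduced simple normal crossings divisor. Its *strata* are the connected components of the intersections of components of this divisor.

### 1.1. Definition

**Definition 1.1.** The *elementary* varieties form the smallest class of smooth projective varieties with the following properties.

- (E0) The point is elementary. A variety is elementary if and only if its connected components are.
- (E1) A smooth projective deformation of an elementary variety is elementary.
- (E2) If all strata of a semistable degeneration are elementary, so is the general fiber.
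- (E3) If a torus acts on $V$ with elementary fixed locus, then $V$ is elementary.
- (E4) If $V$ and a smooth subvariety $Z\subset V$ are elementary, so is $\mathrm{Bl}_ZV$. ◊

Transverse sections form an open subset of a vector space. By (E1), we may therefore always take the equations of a complete intersection to be general in any base-point-free linear systems of the given type.

**Lemma 1.2.**

(i) *Suppose $Z$ and $\mathrm{Bl}_ZV$ are elementary, and the normal bundle $N$ of $Z$ is a sum of line bundles. Then $V$ is elementary.*

(ii) *Let $\mathcal E$ be a set of globally generated line bundles on $Y$. If all complete intersections of members of $\mathcal E$ are elementary, then so are all complete intersections of tensor products of members of $\mathcal E$.*

*Proof.* (i) The degeneration to the normal cone has strata $\mathrm{Bl}_ZV$, $\mathbb P(N)$ and $\mathbb P(N\oplus\mathcal O)$. The last two are elementary by (E3).

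(ii) This is the induction of [ABPZ]. A complete intersection of type $(\dots,L'\otimes L'')$ degenerates semistably to $X'\cup_D\mathrm{Bl}_ZX''$. The varieties $X'$, $X''$, $D$, $Z$ have types
$$(\dots,L'),\quad(\dots,L''),\quad(\dots,L',L''),\quad(\dots,L',L'',L'\otimes L'').$$
Induct on the dimension, and then on the total number of tensor factors. ∎

### 1.2. Tautological classes

**Proposition 1.3.** *Elementary varieties are tautological.*

*Proof.* We check that tautological varieties satisfy (E0)–(E4). The first two properties are clear.

(E2) By [MR, Theorem C], the following holds for a smooth projective variety flat over a complete curve, with simple normal crossings singular fibers. If the strata of one singular fiber are tautological, then so are the smooth fibers. A semistable degeneration is put in this form by compactifying and performing semistable reduction at the other points, using a base change unramified over the special point. The theorem is stated for primary insertions, and descendants follow from the usual comparison with ancestors.

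(E4) This is the class-valued form of [Fan, Theorem B], as recorded in step (iv) of the proof of [ABPZ, Theorem E].

(E3) Choose a subgroup $\mathbb G_m$ with the same fixed locus. All cohomology classes of $V$ lift equivariantly. We apply virtual localization [GP], in the form given in [MM, §2] for actions with non-isolated orbits. It expresses a Gromov–Witten class of $V$ through a finite sum over graphs.

A vertex carries the virtual class of stable maps to a fixed component $F$, twisted by the inverse Euler class of $R\pi_*f^*N_F$. An edge carries a space of chains of rational curves with special points only at the two ends. Stabilization contracts these chains, so the map to $\overline{\mathcal M}_{g,n}$ does not depend on the edge factors. After we split the diagonals and expand the node terms, integration over an edge factor only produces descendant insertions at the adjacent vertices.

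Grothendieck–Riemann–Roch expresses the twist through descendants and boundary terms [CG]. Each graph thus contributes a linear combination of push-forwards, by gluing and forgetful maps, of Gromov–Witten classes of the fixed locus. ∎

### 1.3. Semistable reduction in locally toric families

**Lemma 1.4.** *Let $Q$ be normal and quasi-projective, and let $(\epsilon,\tau):Q\to\mathbb A^n\times\mathbb A^1$ be smooth where $\tau\ne0$. Let $\mathfrak a$ be an ideal sheaf with zero set $\{\tau=0\}$. Suppose that each point $q$ with $\tau(q)=0$ has an étale chart $\mathbb A^n\times U$, with $U$ affine toric, in which $\epsilon$ is the projection, $\tau$ is a primitive character of $U$, and $\mathfrak a$ comes from a monomial ideal of $U$.*

*Then, after a base change $\tau=\sigma^m$, there is a projective modification $\widetilde Q$ of $Q$, trivial over $\sigma\neq0$, with the following properties.*

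(i) *The divisor $\{\sigma=0\}$ is reduced with simple normal crossings. Its strata and $\widetilde Q$ are smooth over $\mathbb A^n$, and $\mathfrak a\mathcal O_{\widetilde Q}$ is invertible.*

(ii) *Over an analytic neighborhood of $q$, the space $\widetilde Q$ agrees with $\mathbb A^n\times\widetilde U$, where $\widetilde U$ is a toric modification of the base change of $U$.*

(iii) *A torus action on $Q$ which preserves $\mathfrak a$ and has $\tau$ as an eigenfunction lifts to $\widetilde Q$ after an isogeny.*

*Proof.* Apply functorial resolution to $Q$, and then functorial principalization to $\mathfrak a$ [Ko, Theorems 3.35 and 3.36]. Both commute with smooth morphisms. They are therefore equivariant, and in each chart they are pulled back from a toric modification of $U$. The support of $\{\tau=0\}$ now has simple normal crossings.

By [KKMS, Chapter II], semistable reduction is completed by a base change, a normalization, and the toroidal modification attached to a projective subdivision of the cone complex. This modification is the normalized blow-up of an ideal which is locally monomial in the boundary. It is thus equivariant under connected groups preserving the boundary, and in the charts it is again pulled back from a toric modification. The product form gives smoothness over $\mathbb A^n$. ∎

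## 2. Lecture hall simplices

### 2.1. Subdivisions

For a lattice polytope $\Delta$ in a lattice $M$, let $M_\Delta\subset M$ be the saturated sublattice parallel to $\Delta$.

**Definition 2.1.**

- Polytopes $\Delta_j$ are *independent* if $\bigoplus_jM_{\Delta_j}\to M$ is injective with saturated image.
- A *path simplex* is a simplex $\Delta=[v_0,\dots,v_k]$ with $v_i-v_{i-1}=m_ie_i$, where the $m_i$ are positive integers and the $e_i$ form a basis of $M_\Delta$.
- A lattice polytope is *divisible* if it is a unimodular simplex, or if it has a nontrivial regular subdivision whose maximal cells are divisible lattice polytopes. ◊

Up to lattice isomorphism, path simplices are the lecture hall simplices. Faces of independent polytopes are independent. Faces of divisible polytopes are divisible, as one sees by restricting the subdivisions.

**Proposition 2.2.** *Every path simplex is divisible.*

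*Proof.* We induct on the normalized volume $m_1\cdots m_k$. Suppose $m=\max m_i>1$, and choose a maximal run $m_{p+1}=\dots=m_q=m$. Put $n=q-p$, and identify the face $\Phi=[v_p,\dots,v_q]$ with
$$\{x\in\mathbb R_{\ge0}^{n+1}:x_0+\dots+x_n=m\},\qquad v_{p+i}=mf_i,$$
where $f_0,\dots,f_n$ is the standard basis.

Set $m_0=m_{k+1}=1$. Let $a$ and $b$ be the largest multiples of $m_p$ and $m_{q+1}$, respectively, which are smaller than $m$. Both are at least $m/2$, so $a+b\ge m$.

For an $n$-dimensional lattice polytope $K\subset\Phi$, let $K^+$ be its join with the vertices of $\Delta$ outside $\Phi$. A regular subdivision of $K$ induces one of $K^+$. Call a path simplex $K=[w_0,\dots,w_n]$ *adapted* if
$$w_0\in v_p+aM_\Phi,\qquad w_n\in v_q+bM_\Phi.$$
In that case $K^+$ is a path simplex. Indeed, the step into $w_0$ and the step out of $w_n$ have the form $m_pe'_p$ and $m_{q+1}e'_{q+1}$, with $e'_i\equiv e_i$ modulo $M_\Phi$. It therefore suffices to cut $\Phi$, by successive regular subdivisions, into at least two adapted simplices.

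**The case $n=1$.** The points $(m,0)$, $(b,m-b)$, $(m-a,a)$, $(0,m)$ lie on $\Phi$ in this order, and the middle two may coincide. They satisfy the two congruences alternately, so the segments between them are adapted when suitably oriented.

**The case $n\ge2$.** The map $\rho(x)=(x_0,x_n)$ projects $\Phi$ onto a triangle. Consider the points
$$A_0=(m,0),\quad A_1=(m-a,0),\quad A_2=(m-a,a),\quad O=(0,0),$$
$$B_0=(0,m),\quad B_1=(0,m-b),\quad B_2=(b,m-b),\quad E=(m-a,m-b).$$
Cut the triangle successively along $A_1B_1$, $A_1B_2$ and $A_2B_1$. Then cut the remaining quadrilateral along its diagonals $A_1A_2$ and $B_1B_2$, which meet at $E$. We obtain the triangles
$$A_1OB_1,\qquad A_1A_0B_2,\qquad A_2B_0B_1,\qquad A_iEB_j\quad(i,j\in\{1,2\}).$$
If $a+b=m$, then $A_2=B_2=E$, and we omit the degenerate ones.

Each listed triangle $ACB$ has $A\in A_0+a\mathbb Z^2$ and $B\in B_0+b\mathbb Z^2$. Moreover, the primitive directions of $AC$ and $CB$ form a basis of $\mathbb Z^2$.

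For a point $D=(x,y)$, put $h_D=m-x-y$ and $D^i=xf_0+h_Df_i+yf_n$ for $1\le i\le n-1$. The preimage in $\Phi$ of a lattice polygon is the convex hull of the points $D^i$ over its vertices. Our cuts therefore lift to hyperplane cuts of lattice polytopes into lattice polytopes.

It remains to subdivide $\rho^{-1}(ACB)$. Let $(\alpha,\gamma,\beta)$ be the barycentric coordinates of $\rho(x)$, and put $s_i=x_1+\dots+x_i$. For $1\le i\le j\le n-1$, consider the region
$$s_{i-1}\le\alpha h_A\le s_i,\qquad s_{j-1}\le\alpha h_A+\gamma h_C\le s_j.$$
The full-dimensional regions are the chambers of a hyperplane arrangement, so they form a regular subdivision. They are the staircase simplices
$$[A^1,\dots,A^i,\ C^i,\dots,C^j,\ B^j,\dots,B^{n-1}].$$
Among the directions of the consecutive steps, each $f_{l+1}-f_l$ with $1\le l\le n-2$ occurs once. These vectors form a basis of the kernel of $\rho$ on $M_\Phi$. The other two primitive directions project to a basis of $\mathbb Z^2$. Hence this is a path simplex. It is adapted because $A^1\in v_p+aM_\Phi$ and $B^{n-1}\in v_q+bM_\Phi$. ∎

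### 2.2. Toric complete intersections

The following is a variant of [MR, Corollary D].

**Proposition 2.3.** *Let $S$ be a smooth projective toric variety, and let $L_j$ be globally generated line bundles whose polytopes $\Delta_j$ are independent and divisible. Every complete intersection $X\subset S$ of type $(L_j)$ is elementary.*

*Proof.* We induct on the total number of lattice points of the $\Delta_j$, and then on $\dim S$. In particular, the statement holds for all proper orbit closures in $S$.

**Some polytope, say $\Delta_1$, is not a unimodular simplex.** Choose a nontrivial regular subdivision into divisible cells, defined by heights $\varphi:\Delta_1\cap M\to\mathbb Z_{\ge0}$. Let $\mathfrak b$ be the base ideal of the sections $\tau^{\varphi(u)}\chi^u$ of $L_1$ on $S\times\mathbb A^1$. Lemma 1.4, applied with $\mathfrak a=\tau\mathfrak b$, gives a toric semistable degeneration of $S$. On it, these sections generate an extension of $L_1$, and we pull back the other $L_j$. By Bertini's theorem, general sections cut out a semistable degeneration of $X$.

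Each stratum $S'$ of the ambient special fiber is toric. Its cone has a ray on whose generator $\sigma$ has order one. Hence its character lattice projects isomorphically onto a saturated sublattice of $M$. The polytopes on $S'$ are a cell of the subdivision of $\Delta_1$ and faces of the other $\Delta_j$. The induction hypothesis and (E2) apply.

**All polytopes are unimodular simplices.** Then $X$ is the preimage of a general product of hyperplanes under a toric morphism
$$S\to\Pi=\prod_j\mathbb P^{\dim\Delta_j}.$$
By independence, the map of tori is surjective with connected kernel. If the kernel is nontrivial, it acts on $X$, and the fixed locus consists of complete intersections in proper orbit closures. We conclude by (E3).

Otherwise $S\to\Pi$ is birational. By equivariant weak factorization [AKMW, Theorem 0.3.1], it factors into blow-ups and blow-downs along orbit closures, through smooth projective toric varieties mapping to $\Pi$. The general product of hyperplanes is transverse to all the centers. Its successive preimages are thus related by blow-ups along centers which are elementary by induction and have split normal bundles. The product of hyperplanes is elementary by (E3). We conclude by (E4) and Lemma 1.2(i). ∎

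## 3. Broken trajectories

### 3.1. Transverse chains

Fix a torus $T$ and a cocharacter $\lambda$, and write $z\cdot y$ for $\lambda(z)y$. By a *GKM variety* we mean a connected smooth projective $T$-variety with finitely many $\lambda$-fixed points and finitely many one-dimensional $T$-orbits. Its Białynicki-Birula cells
$$Y_u^+=\{y:\lim_{z\to0}z\cdot y=u\},\qquad Y_u^-=\{y:\lim_{z\to\infty}z\cdot y=u\}$$
are smooth and of complementary dimensions.

**Definition 3.1.** A *chain* is a diagram of equivariant morphisms of smooth projective $T$-varieties
$$Y_1\to R_1\leftarrow Y_2\to\cdots\to R_{r-1}\leftarrow Y_r$$
whose *factors* $Y_j$ are GKM. It is *transverse* if, for all $j\le k$, the scheme
$$C^+\times_{R_j}Y_{j+1}\times_{R_{j+1}}\cdots\times_{R_{k-2}}Y_{k-1}\times_{R_{k-1}}C^-$$
is empty or smooth of the expected dimension. Here:

- $C^+$ is any cell $(Y_j)^+_u$, and for $j=1$ we also allow $C^+=Y_1$;
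- $C^-$ is any cell $(Y_k)^-_v$, and for $k=r$ we also allow $C^-=Y_r$;
- for $j=k$, the scheme is $C^+\cap C^-\subset Y_j$.

The *total space* of the chain is $Y_1\times_{R_1}\cdots\times_{R_{r-1}}Y_r$. ◊

Until §3.4, let $Y$ be a single GKM variety with transverse cells, and let $L$ be a globally generated $T$-linearized line bundle on $Y$.

A section $s$ has *weight* $a$ if $s(z\cdot y)=z^a\,(z\cdot s(y))$. The weight of a linearized bundle at a fixed point $u$ is the weight of any eigensection not vanishing at $u$.

Choose a linearized very ample bundle $\mathcal O(1)$, and let $a_1<\dots<a_n$ be its weights at the fixed points. A fixed point of weight $a_i$ has *level* $i$. After twisting $\mathcal O(1)$ by a high power of $L$ and then squaring it, we may assume that $L$ has the same weight $\ell_i$ at all points of level $i$, and that $a_{i+1}-a_i\ge2$.

### 3.2. The space of trajectories

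Let $\alpha(y)$ and $\beta(y)$ be the smallest and largest weights of homogeneous coordinates not vanishing at $y$. They are the weights of $\mathcal O(1)$ at the limits of $z\cdot y$ as $z\to0$ and $z\to\infty$.

Let $\Gamma\subset Y\times Y\times\mathbb A^1$ be the closure of $\{(y,y',t):t\ne0,\ y=t\cdot y'\}$. For coordinates $\xi,\xi'$ of weights $a\ge b$, we have on $\Gamma$
$$\xi(y)\,\xi'(y')=t^{a-b}\,\xi'(y)\,\xi(y').$$
So $\beta(y)\le\alpha(y')$ when $t=0$. In case of equality, $(y,y')\in Y_u^-\times Y_u^+$ for some $u$. Let $\Gamma_i\subset\Gamma$ be the open set where either $t\ne0$ or $\beta(y)=\alpha(y')=a_i$.

**Lemma 3.2.** *The morphism $\Gamma_i\to\mathbb A^1$ is smooth. Its zero fiber is $\bigsqcup_uY_u^-\times Y_u^+$, where $u$ runs over the fixed points of level $i$.*

*Proof.* The torus $\mathbb G_m^2$ acts on $\Gamma_i$, and the orbit closure of any point of $Y_u^-\times Y_u^+\times\{0\}$ contains $(u,u,0)$. It suffices to work near that point.

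Choose local coordinates $f$ at $u$ which are eigenfunctions. Their weights $k$ are nonzero. On $\Gamma$ we have $f(y)=t^kf(y')$ if $k>0$, and $f(y')=t^{-k}f(y)$ if $k<0$. These equations define a germ which is smooth over $\mathbb A^1$ and has dimension $\dim Y+1$, so it equals the germ of $\Gamma$. Its zero fiber has dimension $\dim Y$, and hence is the germ of $Y_u^-\times Y_u^+$. ∎

The *space of trajectories* is
$$Z(Y)=\Gamma_1\times_Y\cdots\times_Y\Gamma_n.$$
Its points are tuples $z=(y_0,\dots,y_n;t_1,\dots,t_n)$ with $(y_{i-1},y_i,t_i)\in\Gamma_i$. An index $i$ with $t_i=0$ is a *break* of $z$, and it determines a *breaking point* of level $i$.

The torus $H=\mathbb G_m^{n-1}$ acts by
$$y_i\mapsto h_i\cdot y_i,\qquad t_i\mapsto h_{i-1}t_ih_i^{-1},\qquad\text{where }h_0=h_n=1.$$
This action commutes with the diagonal action of $T$.

**Lemma 3.3.**

(i) *The morphism $(t_i):Z(Y)\to\mathbb A^n$ is smooth.*

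(ii) *There is a geometric quotient $Z(Y)/H$, projective over $\mathbb A^1$ via $t=\prod t_i$. Over $t\ne0$, the map $(y_0,t)$ identifies it with $Y\times\mathbb G_m$.*

(iii) *The fiber of $Z(Y)/H$ over $t=0$ has finitely many $T$-fixed points.*

(iv) *Let $z$ have breaks $i_0<\dots<i_k$. Its stabilizer in $H$ is $\prod_{c=1}^k\mu_{n_c}$ for some integers $n_c\geq 1$. The stabilizer acts on the coordinate $t_{i_0}\cdots t_{i_{c-1}}$ through a faithful character of its $c$-th factor. The integer $\ell_{i_c}-\ell_{i_{c-1}}$ is a nonnegative multiple of $n_c$.*

*Proof.* (i) A fiber is either $Y$ or a disjoint union of products
$$Y^-_{u_0}\times(Y^+_{u_0}\cap Y^-_{u_1})\times\dots\times(Y^+_{u_{k-1}}\cap Y^-_{u_k})\times Y^+_{u_k}.$$
By transversality, these are smooth of the expected dimension. The Jacobian criterion, applied to $Z(Y)\subset\prod\Gamma_i$, gives the claim.

(ii) Define a closed subscheme $\overline Z\subset Y^{n+1}\times\mathbb A^n$ by using $\Gamma$ in place of each $\Gamma_i$. Choose integers $b_i$ with $a_i<b_i<a_{i+1}$. Linearize $\mathcal O(1)^{\boxtimes(n+1)}$ so that, for $0<i<n$, a coordinate of $y_i$ of weight $a$ has character $h_i^{a-b_i}$.

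A cocharacter $\rho$ of $H$, with $\rho_0=\rho_n=0$, has a limit at a point exactly when $\rho_{i-1}\ge\rho_i$ for all $i$ with $t_i\ne0$. By the Hilbert–Mumford criterion [GHH], the point is semistable (respectively stable) if and only if
$$\sum_{\rho_i>0}\rho_i(\alpha(y_i)-b_i)+\sum_{\rho_i<0}\rho_i(\beta(y_i)-b_i)\tag{3.1}$$
is $\le0$ (respectively $<0$) for all such $\rho\neq0$.

Suppose the point is semistable and $t_i=0$. The cocharacter whose only nonzero entry is $\rho_i=1$ gives $\alpha(y_i)\le a_i$. The cocharacter whose only nonzero entry is $\rho_{i-1}=-1$ gives $\beta(y_{i-1})\ge a_i$. These inequalities are automatic for $i=n$ and $i=1$, respectively. Since $\beta(y_{i-1})\le\alpha(y_i)$, the point lies in $Z(Y)$.

Conversely, take a point of $Z(Y)$. If $\rho_i>0$, there is a break at an index $\le i$, so $\alpha(y_i)\le a_i$. If $\rho_i<0$, there is a break at an index $>i$, so $\beta(y_i)\ge a_{i+1}$. Every term of (3.1) is then negative.

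Thus $Z(Y)$ is both the stable and the semistable locus, and its quotient is projective over $\operatorname{Spec}\mathbb C[t_1,\dots,t_n]^H=\operatorname{Spec}\mathbb C[t]$. The description over $t\ne0$ is immediate.

(iii) At a $T$-fixed class, $y_0$ and $y_n$ are fixed, and each segment between two breaks is a one-dimensional $T$-orbit. There are finitely many choices of breaks and of such data, and each choice determines the $H$-orbit.

(iv) An element $h$ of the stabilizer has $h_i=1$ for $i<i_0$ and for $i\ge i_k$. It is constant on each block $i_{c-1}\le i<i_c$, with an arbitrary value in the stabilizer $\mu_{n_c}$ of the non-fixed point $y_{i_{c-1}}$. It multiplies $t_{i_0}\cdots t_{i_{c-1}}$ by the inverse of that value. Finally, the orbit map $\mathbb P^1\to Y$ of $y_{i_{c-1}}$ has degree $n_c$ onto its image, and the pull-back of $L$ has degree $\ell_{i_c}-\ell_{i_{c-1}}$. ∎

### 3.3. Sections

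Write $x_+=\max(x,0)$.

**Lemma 3.4.** *Let $s\in H^0(Y,L)$ have weight $a$. Then*
$$\hat s=s(y_0)\Big/\prod_it_i^{(a-\ell_i)_+}$$
*is a regular section of $y_0^*L$ on $Z(Y)$. If $z$ has a breaking point $u$ at which $L$ has weight $a$, then $\hat s(z)\ne0$ if and only if $s(u)\ne0$.*

*Proof.* On $\Gamma_i\cap\{t\ne0\}$, consider $\theta_i=t^{\ell_i}\lambda(t):L_{y'}\to L_y$. For $u$ of level $i$, choose an eigensection $p$ with $p(u)\ne0$. It vanishes nowhere on $Y_u^\pm$, and $\theta_i(p(y'))=p(y)$. So $\theta_i$ extends to an isomorphism on all of $\Gamma_i$. For every $m$ we have
$$s(y_0)=\prod_{i\le m}t_i^{a-\ell_i}\;\theta_1\cdots\theta_m\big(s(y_m)\big).$$

By Lemma 3.3(iv), the $\ell_i$ are nondecreasing along the breaks of $z$. We can therefore choose $m$ so that $\ell_i\le a$ for the breaks $i\le m$, and $\ell_i\ge a$ for the breaks $i>m$. Near $z$, the section $\hat s$ then agrees with $s(y_m)$ up to an isomorphism of line bundles.

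For the last assertion, take $m$ to be the level of $u$. Then $y_m\in Y_u^+$, and the invariant function $s/p$ has the same value at $y_m$ as at $u$. ∎

### 3.4. Trajectories in a chain

Now let $Y$ be the total space of a transverse chain, with a globally generated linearized line bundle $L_j$ on each factor. Put
$$Z=Z(Y_1)\times_{R_1}\cdots\times_{R_{r-1}}Z(Y_r),$$
where the last point of each trajectory is matched with the first point of the next.

Let $\mathcal N_j$ be the set of levels of $Y_j$, and let $\mathcal N=\bigsqcup_j\mathcal N_j$. From now on $H$ denotes the product of the tori acting on the $Z(Y_j)$. We pull $L_j$ back to $Z$ by the first point of the $j$-th trajectory, which is $H$-invariant.

The fibers of $(t_i):Z\to\mathbb A^{\mathcal N}$ are disjoint unions of products of the schemes in Definition 3.1. As in Lemma 3.3(i), this morphism is therefore smooth. The quotient $Z/H$ is closed in the product of the quotients of the $Z(Y_j)$. It is thus projective over $\mathbb A^r$, with finitely many $T$-fixed points over the origin.

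## 4. Gromov–Witten theory of complete intersections

Replacing a factor $Y_j$ by $Y_j\xrightarrow{\rm id}Y_j\xleftarrow{\rm id}Y_j$ preserves both transversality and the total space. By this remark and Lemma 1.2(ii), it suffices to prove Theorem B for a complete intersection of type $(L_j)_{j\in J}$, where $J\subset\{1,\dots,r\}$ and $L_j$ comes from $Y_j$. We put $L_j=\mathcal O$ for $j\notin J$ and use the notation of §3.4.

### 4.1. The family

Choose an interval containing all weights of the spaces $H^0(Y_j,L_j)$. Choose a strictly concave quadratic polynomial $\varphi$ with rational coefficients such that, on this interval,
$$\varphi>0,\qquad-1<\varphi'<0.$$
Let $N$ be a positive integer with $N\varphi(\mathbb Z)\subset\mathbb Z$. Define $W\subset Z\times\mathbb A^{\mathcal N}\times\mathbb A^{\mathcal N}\times\mathbb A^1$, with coordinates $(z,\epsilon,x,\tau)$, by the equations
$$t_i(z)=\epsilon_ix_i\quad(i\in\mathcal N),\qquad\tau^N=\prod_{i\in\mathcal N_j}x_i\quad(1\le j\le r).$$
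It is smooth over the normal toric variety defined by the second group of equations.

Let $H$ act on $x_i$ as it does on $t_i$, and trivially on $\epsilon$ and $\tau$. Since $W$ is affine over $Z$, the quotient $Q=W/H$ exists and is normal and quasi-projective. Where $\tau\ne0$, the action is free and $(\epsilon,\tau)$ is smooth. The fiber $Q_{\mathbf 1}$ over $\epsilon=(1,\dots,1)$ is projective over the $\tau$-line. Its fibers over $\tau\ne0$ are isomorphic to $Y$, compatibly with the $L_j$.

The parameters $\epsilon$ provide extra symmetry. Besides $T$, the torus
$$\Lambda=\Big\{c\in\mathbb G_m^{\mathcal N}:\prod_{i\in\mathcal N_j}c_i=1\text{ for all }j\Big\}$$
acts on $Q$, by $(\epsilon_i,x_i)\mapsto(c_i^{-1}\epsilon_i,c_ix_i)$.

For $s\in H^0(Y_j,L_j)$ of weight $a$, set
$$\nu_{j,a}=\tau^{N\varphi(a)}\prod_{i\in\mathcal N_j}x_i^{(a-\ell_i)_+},\qquad s^\natural=\nu_{j,a}\,\hat s.$$
The section $s^\natural$ is $H$-invariant, so it descends to $Q$. On $Q_{\mathbf 1}$ it equals $\tau^{N\varphi(a)}s$. Let $\mathfrak b_j$ be the base ideal of all these sections. By Lemma 3.4 and global generation, $\mathfrak b_j$ is trivial where $\tau\neq0$.

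**Charts.** Let $q\in Q$ be represented by $w=(z,\epsilon,x,0)$, with stabilizer $H_w$. Put
$$I(q)=\{i:x_i=0\},\qquad I_j=I(q)\cap\mathcal N_j=\{i_0<\dots<i_k\}.$$
Each $I_j$ is nonempty and consists of breaks of $z$.

Take a Luna slice through $(z,\epsilon,x)$ in the smooth variety $\{t_i=\epsilon_ix_i\}$. The functions $\epsilon_i$, and the $x_i$ with $i\in I(q)$, are constant along the orbit and have independent differentials. They are thus part of a system of $H_w$-eigencoordinates on the slice. For each $j$, absorb the unit $\prod_{i\in\mathcal N_j\setminus I_j}x_i$ into one coordinate indexed by $I_j$. We obtain an étale chart $\mathbb A^{\mathcal N}\times U$ of $Q$, where
$$U=\Big(\mathbb A^e\times\Big\{\tau^N=\prod_{i\in I_j}x_i\text{ for all }j\Big\}\Big)\Big/H_w\tag{4.1}$$
and $q$ lies over the origin of $U$. Before the quotient by $H_w$, a basis of the character lattice consists of $\tau$, the coordinates of $\mathbb A^e$, and the partial products
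$$\pi_{j,c}=x_{i_0}\cdots x_{i_{c-1}}\qquad(1\le c\le k).$$

Let $K$ be a common multiple of the orders of all stabilizers. Each ideal $(\nu_{j,a}^K)$ descends to $Q$. The ideal
$$\mathfrak a=\tau\prod_{j\in J}\Big(\sum_a(\nu_{j,a}^K)\Big)$$
is $(T\times\Lambda)$-invariant and is monomial in the charts. Let $\widetilde Q$ be the semistable model given by Lemma 1.4.

### 4.2. Dominant weights

Consider an arc in $W$ which is centered at $w$ and not contained in $\{\tau=0\}$. Let $\Omega_j$ be the set of weights $a$ of $H^0(Y_j,L_j)$ for which $\nu_{j,a}$ has the smallest order along the arc.

**Lemma 4.1.** *We have $\Omega_j\subset\{\ell_{i_0},\dots,\ell_{i_k}\}$. For $a<b$ in $\Omega_j$, the ratio $\nu_{j,b}/\nu_{j,a}$ equals*
$$\prod_{c\,:\ a\le\ell_{i_{c-1}}<\ell_{i_c}\le b}\pi_{j,c}^{\ \ell_{i_c}-\ell_{i_{c-1}}}\tag{4.2}$$
*up to a Laurent monomial in $\tau$ and the $x_i$ with $i\notin I(q)$.*

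*Proof.* Normalize orders so that $\tau^N$ has order $1$, and let $\omega_i$ be the order of $x_i$. Then $\sum_{i\in I_j}\omega_i=1$, and the order of $\nu_{j,a}$ is
$$\varphi(a)+\sum_{i\in I_j}\omega_i(a-\ell_i)_+.$$
As a function of $a$, this has derivative $\varphi'<0$ to the left of $\ell_{i_0}$, and derivative $\varphi'+1>0$ to the right of $\ell_{i_k}$. It is strictly concave between consecutive values $\ell_{i_c}$. Its minimum is therefore attained only at such values, which are weights of $H^0(Y_j,L_j)$ by global generation. Formula (4.2) follows by comparing exponents. ∎

We will use the following consequence twice.

(∗) *As $j$ varies and $(a,b)$ runs over the pairs of consecutive elements of $\Omega_j$, the products (4.2) involve nonempty, pairwise disjoint sets of variables $\pi_{j,c}$.*

For $a\in\Omega_j$, let $u_a$ be a breaking point of weight $a$ with index in $I_j$. Choose a $T$-eigensection $s_a$ of $L_j$ with $s_a(u_a)\neq0$. By Lemma 3.4, $\hat s_a(z)\ne0$. Hence the order of $\mathfrak b_j$ along the arc is the minimal order of the $\nu_{j,a}$.

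Arcs in $\widetilde Q$ lift to $W$ after a ramified cover. So, for $j\in J$, the ideal $\mathfrak b_j^K$ has the same order along all such arcs as $\sum_a(\nu_{j,a}^K)$, which is invertible on $\widetilde Q$. Since $\widetilde Q$ is normal, the two ideals agree there, and $\mathfrak b_j\mathcal O_{\widetilde Q}$ is invertible. The sections $s^\natural$ generate the line bundle
$$\mathcal L_j=L_j\otimes\mathfrak b_j\mathcal O_{\widetilde Q}.$$

Let $p\in\{\sigma=0\}$, and take an arc centered at $p$. For $s$ of weight $a$, the section $s^\natural$ of $\mathcal L_j$ is nonzero at $p$ exactly when $a\in\Omega_j$ and $s(u_a)\ne0$. In particular, $\Omega_j$ depends only on $p$. We deduce:

(∗∗) *Let $F\subset\{\sigma=0\}$ be closed and irreducible, and define $\Omega_j$ and $s_a$ at a general point of $F$. Then the sections $s_a^\natural$, for $a\in\Omega_j$, generate $\mathcal L_j|_F$.*

### 4.3. The strata

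**Lemma 4.2.** *Let $q\in Q$ have $\tau(q)=0$, and suppose that $\epsilon_i(q)\ne0$ for all $i\notin I(q)$. Let $S$ be a stratum of $\{\sigma=0\}$, and let $F$ be an irreducible component of the fiber of $S$ over $q$. Then $F$ is a smooth projective toric variety, and the polytopes of the $\mathcal L_j|_F$ are independent path simplices.*

*Proof.* By Lemma 1.4(ii), $F$ is an orbit closure in a smooth toric modification $\widetilde U$ of the base change of (4.1). Let $M$ be the character lattice of $\widetilde U$. It consists of the $H_w$-invariant Laurent monomials in $\sigma$, the $\pi_{j,c}$, and the coordinates of $\mathbb A^e$.

The hypothesis implies that $I(q)$ is the full set of breaks of $z$. So Lemma 3.3(iv) gives $H_w=\prod_{j,c}\mu_{n_{j,c}}$, and shows that the invariant monomials in $\sigma$ and the $\pi_{j,c}$ are generated by $\sigma$ and
$$\eta_{j,c}=\pi_{j,c}^{\,n_{j,c}}.$$
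These elements span a saturated sublattice of $M$. Hence the $\eta_{j,c}$ are part of a basis of $M/\mathbb Z\sigma$. By the divisibility in Lemma 3.3(iv), each product (4.2) is a monomial in the $\eta_{j,c}$.

The ratio $s_b^\natural/s_a^\natural$ is the product of (4.2), a power of $\sigma$, and a unit near $q$. That unit is constant on $F$. By (∗∗), the polytope of $\mathcal L_j|_F$ is thus the convex hull of points indexed by $\Omega_j$, whose consecutive differences modulo $\sigma$ are the monomials (4.2). By (∗), the primitive directions of all these differences are together part of a basis of $M/\mathbb Z\sigma$.

Finally, $F$ lies in a reduced component of $\{\sigma=0\}$, so its character lattice embeds in $M/\mathbb Z\sigma$ as a saturated sublattice. The primitive directions are therefore part of a basis of that lattice as well. ∎

**Proposition 4.3.** *Every complete intersection of type $(\mathcal L_j)_{j\in J}$ in a stratum of the special fiber of $\widetilde Q_{\mathbf 1}$ is elementary.*

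*Proof.* Such a stratum is a connected component of the fiber over $\epsilon=\mathbf 1$ of a stratum $S$ of $\{\sigma=0\}\subset\widetilde Q$. Let $I$ be the set of indices $i$ such that $x_i$ vanishes on the image of $S$. It meets every $\mathcal N_j$. Put $Z_I=\{t_i=0\text{ for }i\in I\}\subset Z$.

**Deformation.** Restrict to the line on which $\epsilon_i=\delta$ for $i\in I$ and $\epsilon_i=1$ for $i\notin I$. Over this line, the locus in $Q$ where all $x_i$ with $i\in I$ vanish is $(Z_I/H)\times\mathbb A^1_\delta$, and $Z_I/H$ is projective. Hence $S$ restricts to a smooth projective family over the line.

The $\mathcal L_j$ are globally generated, so general sections are transverse on both fibers $\delta=1$ and $\delta=0$. By (E1), it suffices to treat a connected component $S^\circ$ of the fiber over $\delta=0$.

The preimage of $\{x_i=0\}$ in $\widetilde Q$ is a union of components of $\{\sigma=0\}$, and all strata are smooth over $\mathbb A^{\mathcal N}$. So a general point of $S^\circ$ maps to a point $q$ with $I(q)=I$. We define $\Omega_j$, $s_a$ and $\pi_{j,c}$ at this general point.

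**Localization.** Let $\Lambda_I\subset\Lambda$ be the subtorus where $c_i=1$ for $i\notin I$. It fixes $z$, $\tau$, and the $x_i$ with $i\notin I$. The $\pi_{j,c}$ form a basis of its character lattice.

The torus $T\times\Lambda_I$ acts on $S^\circ$, and the ratios $s_b^\natural/s_a^\natural$ are eigenfunctions. Let $T'$ be the identity component of the subgroup fixing all these ratios. By (∗), the characters of the consecutive ratios are linearly independent on $\Lambda_I$. Therefore $T'\to T$ is surjective.

By (∗∗), general linear combinations of the $s_a^\natural$ cut out a complete intersection $X^\circ\subset S^\circ$, and it is $T'$-invariant. Its fixed locus is a disjoint union of complete intersections in the components $F_0$ of $(S^\circ)^{T'}$.

Since $T'$ surjects onto $T$, each $F_0$ lies over one of the finitely many $T$-fixed points of $Z_I/H$. It is thus a fixed component for the action of $T'$ on a toric variety $F$ as in Lemma 4.2.

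The dense torus of $F$ is a maximal torus of $\operatorname{Aut}^\circ(F)$. So an element of $\operatorname{Aut}^\circ(F)$ carries $F_0$ to an orbit closure, and this element acts trivially on $\operatorname{Pic}(F)$. Thus $F_0$ is toric, and the polytopes of the $\mathcal L_j|_{F_0}$ are faces of independent path simplices. By Propositions 2.2 and 2.3, the fixed locus of $X^\circ$ is elementary. We conclude by (E3). ∎

### 4.4. Proof of Theorem B

By Bertini's theorem, a general complete intersection of type $(\mathcal L_j)_{j\in J}$ in $\widetilde Q_{\mathbf 1}$ is smooth and transverse to all strata. It is therefore a semistable degeneration over the $\sigma$-line. Its general fiber is a complete intersection of type $(L_j)_{j\in J}$ in $Y$, and its strata are elementary by Proposition 4.3. The theorem follows from (E2) and Proposition 1.3. ∎

### 4.5. Proofs of Theorems A and C

Let $T\subset B\subset P$ be a maximal torus and a Borel subgroup, let $B^-$ be the opposite Borel subgroup, and let $\lambda$ be regular dominant.

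**Homogeneous spaces.** The tangent weights of $G/P$ at a fixed point are pairwise non-proportional roots, so $G/P$ is GKM. Its cells are the orbits of $B$ and $B^-$, which are transverse because $\mathfrak b+\mathfrak b^-=\mathfrak g$. The line bundles defining a nonempty complete intersection have nonzero sections, and so are globally generated by homogeneity. Theorem A is thus a case of Theorem B with one factor. ∎

**Schubert varieties.** Let $Y\subset G/P$ be a smooth Schubert variety. It is GKM. Its attracting cells are $B$-orbits, and its repelling cells are the transverse intersections of $B^-$-orbits with $Y$. Intersecting the equality $T_y(By)+T_y(B^-y)=T_y(G/P)$ with $T_yY$ shows that these cells are transverse in $Y$.

**Projective bundles.** A smooth equivariant morphism of GKM varieties restricts to submersions between cells. Indeed, this holds at the fixed point of each cell, and so everywhere by equivariance.

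Let $K_1,K_2$ be equivariant vector bundles on $Y$. Suppose that $Y$ and the bundles of lines $\mathbb P(K_1)$ and $\mathbb P(K_2)$ are GKM with transverse cells. We claim that the same holds for $\mathbb P(K_1\oplus K_2)$, once we enlarge $T$ by a factor scaling $K_2$ and give $\lambda$ a large weight in that factor.

The complement of $\mathbb P(K_1)\sqcup\mathbb P(K_2)$ is a $\mathbb G_m$-bundle over $\mathbb P(K_1)\times_Y\mathbb P(K_2)$. Its one-dimensional orbits are the fibers over the finitely many fixed points, which gives the GKM property.

The attracting cells are those of $\mathbb P(K_2)$, together with the preimages of those of $\mathbb P(K_1)$ under linear projection. The repelling cells are described symmetrically. The only intersections to examine are those of two preimages. They are transverse because the cells of the $\mathbb P(K_i)$ submerse onto transverse cells of $Y$. This proves the claim, and Theorem C(1) follows by induction.

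**Bott–Samelson varieties.** Such a variety is the total space of a chain
$$\mathrm{pt}\to G/P_1\leftarrow G/B\to G/P_2\leftarrow\cdots\leftarrow G/B,$$
where the $P_i$ are minimal parabolic subgroups and the point is $B$-fixed [Ma].

Consider a fiber product in Definition 3.1 with $j<k$. Omitting its last term leaves a smooth $B$-variety, because the maps $G/B\to G/P_i$ are smooth. The last term is a smooth $B^-$-variety. Their equivariant maps to $G/P_{k-1}$ are transverse, so the chain is transverse. By [LT, §3], every globally generated line bundle on a Bott–Samelson variety is a tensor product of pull-backs of globally generated bundles from the factors. This proves Theorem C(2).

**Vector bundles on Grassmannians.** Let $Y$ be a Grassmannian. Each of $\mathcal U^\vee(d)$ and $\mathcal Q(d)$ has the form $E=(V/K)\otimes L$. Here $V$ is a trivial bundle, $K$ is $\mathcal Q^\vee$ or $\mathcal U$, and $L=\mathcal O(d)$. The variety $\mathbb P(K)$ is homogeneous. By the claim above, $Y_E=\mathbb P(K\oplus L^{-1})$ is GKM with transverse cells.

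The bundle $\mathcal O_{Y_E}(1)$ is globally generated. A general section $s$ of $V\otimes L$ gives $\operatorname{rk}V$ sections of it, through the map
$$K\oplus L^{-1}\to V,\qquad(k,e)\mapsto k-s(e).$$
Their common zero scheme is isomorphic to the zero scheme of the induced section of $E$, which is transverse.

A general zero locus of $E_1\oplus\dots\oplus E_m$ is therefore, up to deformation, a complete intersection in the total space of the chain
$$Y_{E_1}\to Y\leftarrow Y_{E_2}\to Y\leftarrow\cdots\leftarrow Y_{E_m}.$$
This chain is transverse, because its maps are smooth and cells submerse onto cells. Summands $\mathcal O(d)$ are pulled back from a factor. This proves Theorem C(3). ∎
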